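\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\XX}{\mathcal X}
\newcommand{\Brays}{\BB_{\mathrm{rays}}}
\newcommand{\Nind}{N_{\mathrm{indifferent}}}
\newcommand{\Ninv}{N_{\mathrm{invisible}}}
\newcommand{\s}{\underline s}
\newcommand{\rr}{\underline r}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\diam}{\operatorname{diam}}
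\newcommand{\dist}{\operatorname{dist}}

\title{Landing of periodic rays and the number of\\ rationally invisible repelling orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benini and Fagella bounded the number of rationally invisible repelling orbits of a transcendental entire function, assuming that all periodic rays land. We prove that unbroken periodic rays always land when there are finitely many singular values, so that this assumption can be removed from their inequality. We then ask whether rationally invisible orbits disappear altogether when no singular value escapes, as they do for polynomials. They do if there is one singular value, which proves a conjecture of Rempe on exponential maps. They need not if there are two.
\end{abstract}

\section{Introduction}

Let $f$ be a transcendental entire function. The set $S(f)$ of its \emph{singular values} is the closure of the set of critical and finite asymptotic values, and the \emph{postsingular set} is the closure of the union of their orbits. We write $f\in\BB$ if $S(f)$ is bounded, and say that $f$ has \emph{finite type} if $S(f)$ is finite. In the latter case the Fatou--Shishikura inequality bounds the number of non-repelling cycles by the number of singular values \cite{Sh87,EL92}.

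Certain repelling cycles can be added to this count. Let $\Brays$ be the class of finite compositions of finite order functions in $\BB$. For these maps the escaping set $I(f)=\{z:f^n(z)\to\infty\}$ is organized in curves called \emph{rays} \cite{RRRS}, and one would like to reach each repelling periodic point along a periodic ray.

\begin{defn}[Rationally invisible orbit]
A repelling periodic orbit is \emph{rationally invisible} if no periodic ray lands on it.
\end{defn}

For a polynomial without escaping critical points, the Douady--Hubbard landing theorem says that all periodic rays land and that no orbit is rationally invisible \cite[\S18]{Mi}. Both statements hold for maps in $\Brays$ with bounded postsingular set \cite{Re08,De,BL14,BR20}. A transcendental map, however, may have singular orbits which are neither bounded nor escaping.

Let $\Ninv$ be the number of rationally invisible orbits, and $\Nind$ the number of Cremer cycles and cycles of Siegel disks. Extending results for polynomials \cite{LP,BCLOS}, Benini and Fagella \cite{BF20} proved that $\Nind+\Ninv$ is at most the number of singular orbits outside attracting and parabolic basins. They make two assumptions. The first is that no singular value \emph{escapes along periodic rays}, that is, has an iterate on a periodic ray. This cannot be dropped (Remark~\ref{rem:exp}). The second is that all periodic rays land, which they expect to follow from the first.

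We confirm this expectation for maps of finite type. We also determine for which numbers of singular values the absence of escaping ones forces $\Ninv=0$.

\begin{mainthm}
Let $f\in\Brays$ have finite type, with no singular value escaping along periodic rays.
\begin{enumerate}
\item[\rm(a)] Every periodic ray lands at a repelling or parabolic periodic point. If at most $q$ singular orbits lie outside attracting and parabolic basins, then
\[\Nind+\Ninv\le q.\]
\item[\rm(b)] If $f$ has only one singular value, and it does not escape, then $\Ninv=0$.
\item[\rm(c)] There is such a map, of the form $f(z)=\exp(e^z+c_1)+c_0$, with exactly two singular values, neither of which escapes, and with $\Ninv\ge1$.
\end{enumerate}
\end{mainthm}

The landing statement needs no growth condition, and it allows infinitely many singular values if all but finitely many lie in a compact forward invariant set (Theorem~\ref{thm:landing}). For such maps in $\Brays$ the inequality holds too. We do not know whether the landing assumption of \cite{BF20} can be removed for the remaining maps with infinitely many singular values.

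Landing of periodic rays was previously known under conditions on the position of the ray, for instance when it avoids the postsingular set \cite{Re08}, and for exponential maps \cite{Re06}. The proof in \cite{Re06} depends on the parameter space being one-dimensional.

The maps in (b) are, up to conjugacy, the exponential maps $e^z+\kappa$. For these, Rempe \cite{Re06} proved $\Ninv\le1$ and conjectured $\Ninv=0$; Benini and Lyubich \cite{BL14} settled the case of a bounded singular orbit. As explained in \cite{Re06}, the conjecture is equivalent to the absence of ghost limbs, so we obtain the following.

\begin{cor}
In the exponential family, the wake of a hyperbolic component is the union of the closure of the component, its subwakes, and certain parameter rays.
\end{cor}

Benini and Rempe \cite[\S1]{BR20} raised the possibility of a landing theorem for maps whose singular orbits do not escape, and Drach and Dudko \cite[\S2.3]{DD26} recently pointed out that none is available beyond one-dimensional families. For maps of finite type, the first half of the Douady--Hubbard theorem holds by (a), and the second half fails by (c).

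Section~\ref{sect:background} collects background. In Section~\ref{sect:traps} we prove landing by showing that a singular value which obstructs the pullback of a periodic ray can be cut off from it for good. Section~\ref{sect:exp} treats exponential maps. There we use a pigeonhole argument of the kind found in \cite{SZ03b,BR20,BF20}, made quantitative so that it needs control of the singular orbit for a finite time only. Section~\ref{sect:example} constructs the example. It combines irrational rotation numbers, which cause invisibility for polynomials \cite{LP}, with the folding of rays by asymptotic values seen in \cite{Dev93,Re07}. The Main Theorem is deduced in Section~\ref{sect:FS}.

\subsection*{Notation}
$\D_r(z)$ is the open disk of radius $r$ about $z$, and $\Log$ is the principal logarithm. The hyperbolic density $\rho_G$ has curvature $-1$; for simply connected $G$, Koebe's theorem gives $\rho_G(z)\ge1/(2\dist(z,\partial G))$. The shift on sequences is $\sigma$, and $\{x\}=x-\lfloor x\rfloor$.

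\section{Background}\label{sect:background}

\subsection*{Periodic rays}

A \emph{periodic ray} of $f$ is an injective curve $\gamma:\R\to I(f)$ such that, for some $p\geq 1$, we have $f^p(\gamma(t))=\gamma(t+1)$ for all $t$, the curve contains no critical point of $f^p$, and $\gamma(t)\to\infty$ as $t\to+\infty$. It \emph{lands} at $z_0\in\C$ if $\gamma(t)\to z_0$ as $t\to-\infty$. By the Snail Lemma \cite[\S16]{Mi}, $z_0$ is then a repelling or parabolic periodic point.

For $f\in\Brays$ these are the unbroken periodic dynamic rays of \cite[\S2]{BF20}. If no singular value escapes along periodic rays, then no periodic dynamic ray is broken.

\begin{thm}[{\cite[Main Theorem]{BF20}}]\label{thm:BF}
Let $f\in\Brays$. Suppose that all periodic rays land, that no singular value escapes along periodic rays, and that at most $q<\infty$ singular orbits lie outside attracting and parabolic basins. Then $\Nind+\Ninv\le q$.
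\end{thm}

We also recall from \cite[Lemma 1]{EL92} that for $f\in\BB$,
\begin{equation}\label{eq:EL}
|zf'(z)/f(z)|\ge2\quad\text{whenever $|f(z)|$ is large enough.}
\end{equation}

\subsection*{Rays for sequences of exponential maps}

The following construction is standard for a single exponential map \cite{SZ03a}. Let $M\ge10$, and take complex numbers $(c_n)_{n\ge1}$ and an \emph{address} $\s=(s_n)_{n\ge0}$ of integers, with $|c_n|\le M$ and $2\pi|s_n|\le M$. An \emph{orbit} is a sequence with $z_{n+1}=e^{z_n}+c_{n+1}$. Put $T(t)=e^t-1$.

\begin{lem}[Ray tails]\label{lem:tails}
For each $t\ge\log(100M)$, exactly one orbit satisfies $|z_n-T^n(t)-2\pi is_n|\le1$ for all $n$. Its starting point $g_{\s}(t)$ is continuous in $(t,\s,(c_n))$, holomorphic in the $c_n$, and satisfies
\[|g_{\s}(t)-t-2\pi is_0|\le4Me^{-t}.\]
Conversely, there is $x_M$ such that every orbit with $\re z_n\ge x_M$ and $|\im z_n-2\pi s_n|<\pi/2$ for all $n$ starts at some $g_{\s}(t)$.
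\end{lem}

\begin{proof}
The map $w\mapsto\Log(w-c_{n+1})+2\pi is_n$ contracts the closed unit disk about $T^{n+1}(t)+2\pi is_{n+1}$ by a factor at least $2$. It sends this disk into the disk of radius $4Me^{-T^n(t)}$ about $T^n(t)+2\pi is_n$. This gives the first part.

For the converse, $x_n=\re z_n$ satisfies $|x_{n+1}-T(x_n)|\le2M+3$. If $x_M$ is large, the numbers $|T^{-1}(x_{n+1})-x_n|=O(Me^{-x_n})$ have sum less than $1/2$. As $T^{-1}$ is $1$-Lipschitz on $[0,\infty)$, the sequence $T^{-n}(x_n)$ converges to some $t$ with $|T^n(t)-x_n|\le1/2$. Also $|\im z_n-2\pi s_n|\le1/2$, since $z_{n+1}-c_{n+1}$ has small argument.
\end{proof}

We extend the \emph{ray} $g_{\s}$ to smaller $t>0$ by lifting along the relation $e^{g_{\s}(t)}+c_1=g_{\sigma\s}(T(t))$, where $g_{\sigma\s}$ refers to the shifted sequence of maps. This is possible until one of the curves being lifted meets the omitted value. Being defined on $[t,\infty)$ is an open condition on $(t,\s,(c_n))$, and the continuous and holomorphic dependence persist.

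Rays are injective, and rays with different addresses are disjoint. Each map $e^z+c$ preserves the vertical order of disjoint curves which tend to $+\infty$, together with their images, within a strip $|\im z-2\pi s|<\pi/2$. Hence the vertical order of rays is the lexicographic order of their addresses.

If $(c_n)$ is periodic, the periodic rays of the composition over one period are exactly the curves $g_{\s}((0,\infty))$ with $\s$ periodic and $g_{\s}$ defined for all $t>0$. Indeed, far out on a periodic ray the real parts of all iterates are uniformly large. So each image of its tail lies in a single strip $|\im z-2\pi s_n|<\pi/2$, and Lemma~\ref{lem:tails} applies.

\section{Traps and landing of periodic rays}\label{sect:traps}

\begin{thm}[Landing]\label{thm:landing}
Let $f\in\BB$ and let $\gamma$ be a periodic ray. Suppose there is a closed set $K$, disjoint from $\gamma$, such that $f(K)\subset K$ and $S(f)\setminus K$ is finite. Then $\gamma$ lands at a repelling or parabolic periodic point. In particular, all periodic rays of a function of finite type land.
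\end{thm}

Since $S(f^p)\subset\bigcup_{j<p}f^j(S(f))$, the hypotheses pass to iterates. We therefore assume throughout this section that $f(\gamma(t))=\gamma(t+1)$.

\begin{defn}[Trap]
A \emph{trap} is an open set $W$ which contains $\gamma((-\infty,t])$ for some $t$ and satisfies $f(\partial W)\cap W=\emptyset$.
\end{defn}

The set $\C\setminus K$ is a trap, and the intersection of two traps is a trap. If a connected set meets a trap $W$ and is mapped into $W$, then it misses $\partial W$ and so lies in $W$.

\begin{lem}[Cutting off a singular value]\label{lem:cut}
Let $\eta$ be an arc from $\gamma(u)$ to a point $s$. Put $\eta^*=\eta\setminus\{\gamma(u)\}$ and $\Lambda=\gamma([u,\infty))\cup\eta$. Suppose that
\begin{enumerate}
\item[\rm(1)] $\eta^*\cap\gamma([u-1,\infty))=\emptyset$;
\item[\rm(2)] $f(\eta^*)\cap\Lambda=\emptyset$;
\item[\rm(3)] the branch of $f^{-1}$ taking $\gamma(u)$ to $\gamma(u-1)$ continues analytically along $\eta\setminus\{s\}$, but not to $s$.
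\end{enumerate}
Then $s\in S(f)$, and some trap does not contain $s$.
\end{lem}

\begin{proof}
By (1), $\Lambda$ is a simple curve from $\infty$ to $s$. Let $\eta'$ be the lift of $\eta\setminus\{s\}$ given by (3). Its limit set on the sphere is connected and contained in $f^{-1}(s)\cup\{\infty\}$, so it is one point. By (3) this point is $\infty$ or a critical point, so $s\in S(f)$.

If it is $\infty$, let $\Gamma=\gamma([u-1,\infty))\cup\eta'$. If it is a critical point, prolong this curve from there by a different lift of $\Lambda$, traversed from $s$ towards $\infty$ and continued as far as possible. This lift tends to $\infty$. It does not meet the first one again, because $f^{-1}(\Lambda)$ contains no Jordan curve: the interior of such a curve would be mapped to a bounded open set with boundary in $\Lambda$. In both cases $\Gamma\subset f^{-1}(\Lambda)$ is a simple curve tending to $\infty$ in both directions, so it divides the plane into two sides.

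By (2), $\eta^*$ misses $\Gamma$. So does $\gamma([u-2,u-1))$, since its image misses $\Lambda$ by (1). We claim that these two sets lie on opposite sides of $\Gamma$.

Three arcs meet at $\gamma(u)$: the outer part of $\gamma$, the inner part of $\gamma$, and $\eta$. Their lifts meet at $\gamma(u-1)$ in the same cyclic order. Traverse $\Gamma$ starting from the outer end of $\gamma$. At both points $\Gamma$ arrives along the first of the three arcs. At $\gamma(u)$ it leaves along the second, and the remaining arc is $\eta$. At $\gamma(u-1)$ it leaves along the third, and the remaining arc is the inner part of $\gamma$. So one remaining arc is on the left of $\Gamma$ and the other is on the right, as claimed.

Let $W$ be the side containing $\gamma([u-2,u-1))$. Since $\Lambda\subset\Gamma\cup\eta^*$, it is disjoint from $\Lambda$. Hence $s\notin W$ and $f(\partial W)\cap W=\emptyset$. Finally, if $r\leq u-1$ and $\gamma([r,u))$ misses $\Lambda$, then $\gamma([r-1,u-1))$ misses $\Gamma$. It therefore lies in $W$, and so $\gamma([r-1,u))$ misses $\Lambda$. By induction $\gamma((-\infty,u-1))\subset W$, and $W$ is a trap.
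\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:landing}]
Choose a trap $W$ containing the least possible number of singular values. This number is finite. Since traps can be intersected, every singular value in $W$ belongs to every trap. After translating the parameter, we may assume $\gamma((-\infty,2])\subset W$.

By the Schoenflies theorem there is a homeomorphism $h$ of $\C$ with $h(t)=\gamma(t)$ for $t\ge-1$. Let
\[Q=h([0,2]\times[-\varepsilon,\varepsilon]),\qquad v_t^*=h(\{t\}\times[-\varepsilon,\varepsilon])\setminus\{\gamma(t)\}\quad(0\le t\le2).\]
The map $f$ is locally injective along $\gamma$ and has no fixed point there. So for small $\varepsilon$ we have $Q\subset W$ and, for all $t\in[0,2]$,
\begin{equation}\label{eq:free}
v_t^*\cap\gamma([-1,\infty))=\emptyset,\qquad f(v_t^*)\cap\big(\gamma([0,\infty))\cup v_t^*\big)=\emptyset.
\end{equation}

We claim that for every $n$ there is a branch $\psi_n:Q\to W$ of $f^{-n}$ with $\psi_n(\gamma(t))=\gamma(t-n)$. Take $\psi_0=\mathrm{id}$, and suppose $\psi_n$ exists. Consider the branch of $f^{-1}$ taking $\gamma(t-n)$ to $\gamma(t-n-1)$. If for every $t\in[0,2]$ it continues along both halves of $\psi_n(v_t^*)$, we obtain $\psi_{n+1}$ on $Q$, and its image lies in $W$ because $W$ is a trap.

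Otherwise there is an arc $\eta$ from $\gamma(t-n)$ to a point $s\in W$, with $\eta^*\subset\psi_n(v_t^*)$, which satisfies condition (3) of Lemma~\ref{lem:cut} for $u=t-n$. Conditions (1) and (2) hold as well, since applying $f^n$ to a point violating them would contradict \eqref{eq:free}. So $s$ is a singular value in $W$ which is missing from some trap. This contradiction proves the claim.

The $\psi_n$ omit $\gamma([3,\infty))$, so they form a normal family on the interior of $Q$. Every limit function is constant. Otherwise, along a subsequence, the sets $\psi_{n_k}(Q)$ would all contain a fixed neighborhood of $\lim\gamma(1-n_k)$. This neighborhood contains an escaping point, whose iterates $f^{n_k}$ would all lie in $Q$.

Thus the spherical diameter of $\gamma([\frac12-n,\frac32-n])$ tends to $0$. It follows that every finite accumulation point of $\gamma(t)$ as $t\to-\infty$ is fixed by $f$. The accumulation set is connected and fixed points are isolated, so $\gamma(t)$ tends to a fixed point or to $\infty$.

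In the second case $\psi_n\to\infty$ locally uniformly. Join $\gamma(\frac12)$ to $\gamma(\frac32)$ by a rectifiable path $\beta$ in the interior of $Q$. By \eqref{eq:EL}, the lengths of $\psi_n(\beta)$ in the metric $|dz|/|z|$ eventually decrease geometrically. Then $\gamma(\frac12-n)$ is bounded, a contradiction. So $\gamma$ lands, and the Snail Lemma completes the proof.
\end{proof}

\section{Repelling orbits of exponential maps}\label{sect:exp}

\begin{thm}\label{thm:exp}
Let $f(z)=e^z+\kappa$ with $\kappa\notin I(f)$. Then every repelling periodic point of $f$ is the landing point of a periodic ray.
\end{thm}

Write $\kappa_n=f^n(\kappa)$ and fix a repelling cycle $\XX$. Let $U$ be a union of small linearizing neighborhoods of its points, and let $\varphi$ be the branch of $f^{-1}$ preserving $\XX$. We choose $U$ so that $\varphi(\overline U)\subset U$ and $\varphi^n(U)$ shrinks to $\XX$. Put $\delta=\dist(\varphi(\overline U),\partial U)$. Below, $R$ is a large number, and $C$ denotes constants independent of $R$.

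The assumption on $\kappa$ enters only through the following lemma.

\begin{lem}[Admissible radii]\label{lem:admissible}
There are arbitrarily large $R$ for which no $n\le R^3$ satisfies both $\re\kappa_n>R$ and $|\im\kappa_j|\le R^4$ for all $j<n$.
\end{lem}

\begin{proof}
This is clear if $\re\kappa_n$ is bounded above, so suppose it is not. Call $k$ a record if $\re\kappa_k>\re\kappa_j$ for all $j<k$. Since $\kappa$ does not escape, there are infinitely many records $k$ such that $k+1$ is not a record. Take a large one and let $R=\re\kappa_k$.

If some $n$ is as in the statement, then $k+2\le n\le R^3$ and $|\im\kappa_{k+1}|\le R^4$. Since $|\kappa_{k+1}-\kappa|=e^R$ and $\re\kappa_{k+1}\le R$, this forces $\re\kappa_{k+1}\le-e^R/2$. Let $r=e^{-(R+1)(k+1)}$. We have $|f'|\le e^{R+1}$ on $\D_1(\kappa_j)$ for $j\le k$, so $f^{k+1}(\D_r(\kappa))\subset\D_1(\kappa_{k+1})$. Hence $f^{k+2}(\D_r(\kappa))$ lies in the disk of radius $e^{1-e^R/2}<r$ about $\kappa$. The orbit of $\kappa$ is then bounded, a contradiction.
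\end{proof}

Fix a large $R$ as in the lemma. Let $b=T(R+5)$, and for $0\le x\le2$ let
\[\Delta(x)=\D_{b-R-x}(b)\subset\{\re z>R\}.\]
The smallest of these disks, $\Delta(2)$, contains the rectangle
\[\Pi=\{R+3\le\re z\le b+1,\ |\im z|\le R^4\}.\]
If $x'-x\ge R^{-3}$, then $\Delta(x')$ is a hyperbolic disk in $\Delta(x)$ of radius at most $\log(2bR^3)\le2R$.

\begin{lem}[A level with small pullbacks]\label{lem:level}
There is an integer $N$ with $R\le N\le CR^2$ such that the following holds. If $\psi$ is a branch of $f^{-N}$ on $\Delta(1)$ and $\psi(\Delta(2))$ meets $U$, then $\diam\psi(\Delta(2))<\delta$.
\end{lem}

\begin{proof}
Call $n$ bad if this property fails for some branch $\psi$ of $f^{-n}$, and put $G_n=\psi(\Delta(1))$. It suffices to show that at most $CR^2$ integers are bad.

If $n$ is bad, $\psi(\Delta(2))$ contains a path which starts in $U$, has Euclidean length $\delta/3$, and has hyperbolic length at most $4R$ in $G_n$. At some point $z_n$ of this path $\rho_{G_n}\le12R/\delta$, so
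\[\D_{2\varepsilon}(z_n)\subset G_n,\qquad\text{where }\varepsilon=\delta/(48R).\]
The points $z_n$ lie in a bounded set independent of $R$, and $G_n$ misses $\XX$. So $\dist(z_n,\partial G_n)\le C$. As $\D_1(f^n(z_n))\subset\Delta(1)$, Koebe's theorem gives $|(f^n)'(z_n)|\ge1/C$, and hence $|(f^{n+1})'(z_n)|\ge e^R/C$.

Suppose $n'\ge n+2$ is also bad and $|z_n-z_{n'}|<\varepsilon$. Then $\D_\varepsilon(z_n)\subset G_{n'}$, so $f^{n+2}$ is injective on this disk. By Koebe's theorem its image under $f^{n+1}$ contains a disk of radius $\varepsilon e^R/C>\pi$, on which $f$ is not injective. This is a contradiction. So the points $z_n$, for bad $n$ of a given parity, are $\varepsilon$-separated, and there are at most $CR^2$ of them.
\end{proof}

Fix such an $N$. Since $R$ is large, $N+1\le R^3$ and $8R(N+3)\le R^4$.

\begin{defn}[Chain]
A \emph{chain} is a backward orbit $(w_n)_{n\ge0}$ of $w_0=b$ such that $w_N\in U$, $w_{n+1}=\varphi(w_n)$ for $n\ge N$, and
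\[|\im w_n|\le8R(N+2-n)\quad\text{for }n\le N+1.\]
\end{defn}

There are finitely many chains, since each of $w_1,\dots,w_N$ is chosen among finitely many preimages. There is also at least one. Indeed, applying $w\mapsto\Log(w-\kappa)$ to $b$ at most $C\log R$ times leads into a fixed compact annulus $\{|\kappa|+1\le|w|\le C\}$. This annulus avoids the exceptional point $\kappa$, so it lies in $f^k(U)$ for a fixed $k$. Thus $b$ has a backward orbit which enters $U$ before time $R$, then follows $\varphi$, and has imaginary parts bounded by $C$.

\begin{lem}[Pullback along a chain]\label{lem:chain}
For each chain $(w_n)$ there are branches $\psi_n$ of $f^{-n}$ on $\Delta(2)$, $n\geq0$, with $f\circ\psi_{n+1}=\psi_n$ and $\psi_n(w_1)=w_{n+1}$. They satisfy $\psi_n(\Delta(2))\subset\varphi^{n-N}(U)$ for $n\ge N$, and $(\psi_n(b))_{n\geq0}$ is again a chain.
\end{lem}

\begin{proof}
Note that $w_1\in\Pi$. Let $D_n=\Delta(n/R^3)$ and $\psi_0=\mathrm{id}$. For $1\le n\le N$ we construct $\psi_n$ on $D_n$, inductively, with $\diam\psi_n(D_{n+1})\le8R$.

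Suppose that $\psi_0,\dots,\psi_n$ have been constructed and $n<N$. For $1\le j\le n$ we have $|\im\psi_j|\le|\im w_{j+1}|+8R\le R^4$ on $D_{n+1}$. If $\kappa=\psi_n(z)$ with $z\in D_{n+1}$, then $|\im\kappa_j|\le R^4$ for $j<n$ and $\re\kappa_n=\re z>R$. This contradicts the choice of $R$. So we can define $\psi_{n+1}=\log(\psi_n-\kappa)$ on $D_{n+1}$, with the branch taking $w_1$ to $w_{n+2}$. The simply connected domain $\psi_n(D_{n+1})$ omits $\kappa$, so
\[|\psi_{n+1}'|=|\psi_n'|/|\psi_n-\kappa|\le2\rho_{D_{n+1}}.\]
Hence $\diam\psi_{n+1}(D_{n+2})\le8R$, which completes the induction.

Now $\psi_N$ is defined on $\Delta(1)$, and $\psi_N(w_1)=w_{N+1}\in\varphi(U)$. By Lemma~\ref{lem:level}, $\psi_N(\Delta(2))\subset U$. Put $\psi_n=\varphi^{n-N}\circ\psi_N$ on $\Delta(2)$ for $n>N$. For $1\le n\le N$ we have
\[|\im\psi_n(b)|\le|\im w_{n+1}|+8R\le8R(N+2-n).\]
The bound is automatic for $n=0$ and $n=N+1$, so $(\psi_n(b))$ is a chain.
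\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Lemma~\ref{lem:chain} defines a self-map of the finite nonempty set of chains. Take a periodic orbit $(w^j_n)_n$, $j\in\Z/k\Z$, of this map, with associated branches $\psi^j_n$. Thus $\psi_n^j(b)=w_n^{j+1}$.

Write $w_1^j=L_j(b)$, where $L_j(w)=\Log(w-\kappa)+2\pi ia_j$ and $a_j\in\Z$. The map $L_j$ sends $\D_{R^4}(b)$ into $\Pi$, and on this disk
\begin{equation}\label{eq:glue}
\psi_n^j\circ L_j=\psi_{n+1}^{j-1},
\end{equation}
because both sides are branches of $f^{-n-1}$ taking $b$ to $w^j_{n+1}$.

Let $g_j$ be the ray with the periodic address $a_ja_{j-1}a_{j-2}\dots$. By Lemma~\ref{lem:tails} with $M=R^4$, it is defined for $t\ge R+5$, the arc $I_j=g_j([R+5,b])$ lies in $\Pi$, and $g_j(R+5)=L_j(g_{j-1}(b))$. By \eqref{eq:glue}, the arcs
\[I_j,\quad\psi_1^{j-1}(I_{j-1}),\quad\psi_2^{j-2}(I_{j-2}),\quad\dots\]
join end to end. They are successive pullbacks of the ray, so they extend $g_j$ to all $t>0$. They converge to $\XX$ by Lemma~\ref{lem:chain}. So $g_j$ lands at a point of $\XX$, and its images land at the others.
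\end{proof}

\section{An invisible orbit without escaping singular values}\label{sect:example}

\begin{thm}\label{thm:example}
There is $c=(c_0,c_1)\in\C^2$ such that $f_c(z)=\exp(e^z+c_1)+c_0$ has a rationally invisible repelling fixed point, and neither of its singular values $c_0$ and $e^{c_1}+c_0$ escapes.
\end{thm}

We start with both singular values on rays which force an irrational rotation number at the fixed point. Each singular value creates long folds in the rays, and we move the other one onto such a fold. Doing this alternately destroys escape while keeping the rotation number irrational.

\subsection*{Good parameters}

Take two planes $\C_0$ and $\C_1$; indices of planes are read modulo $2$. Let $F=F_c$ send $z\in\C_{j-1}$ to $e^z+c_j\in\C_j$, so that $f_c=F^2|_{\C_0}$. We write $g^j_{\s}$ for the ray in $\C_j$ with address $\s$.

Fix a large $X>0$ and let $c\in\Omega=\D_{10}(X)^2$. The maps $w\mapsto\Log(c_j-w)+\pi i$ strictly contract $\D_1(\log X+\pi i)$ into itself. So $F$ has a repelling cycle $p_0\in\C_0$, $p_1\in\C_1$ in this disk, holomorphic in $c$, with
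\[p_{j-1}=\Log(c_j-p_j)+\pi i.\]

Let $\alpha=(\alpha_0,\alpha_1)\in(0,1)^2$ be such that $\theta=\alpha_0+\alpha_1$ is irrational. For $x\in\R$ define addresses $A_j(x)$ recursively: the first entry is $\lfloor x+\alpha_{j+1}\rfloor$, and it is followed by $A_{j+1}(\{x+\alpha_{j+1}\})$. Each $A_j$ is nondecreasing in the lexicographic order. Put $\s^j=A_j(\alpha_j)$, so that
\[A_{j-1}(0)=0\s^j,\qquad A_{j-1}(1)=1\s^j.\]
The entries of $\s^j$ are $0$ and $1$, and $1$ has frequency $\theta/2$. Hence $\s^j$ is not eventually periodic. Each entry is a difference of integer parts of sums of the $\alpha_j$. So it does not change when $\alpha_0$ and $\alpha_1$ are increased by sufficiently small amounts.

Consider a curve with a distinguished end tending to $+\infty$ within a horizontal strip. For $z$ not on the curve, let $\arg_z(w)$ be the continuous argument of $w-z$ along the curve which tends to $0$ at that end.

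\begin{defn}[Good parameter]
A parameter $c\in\Omega$ is \emph{good} if there are $\alpha$ as above and $t_0,t_1>0$ such that:
\begin{enumerate}
\item[(G1)] each $g^j_{\s^j}$ is defined on $[t_j,\infty)$, and $c$ is an isolated solution of the system $c_j=g^j_{\s^j}(t_j)$, $j=0,1$;
\item[(G2)] along $\Lambda_j=g^j_{\s^j}([t_j,\infty))$ we have $|\arg_{p_j}(c_j)|<\pi$, for $j=0,1$.
\end{enumerate}
\end{defn}

Good parameters exist. Take any $\alpha$ and $t_0=t_1=X$. By Lemma~\ref{lem:tails}, $c\mapsto(g^0_{\s^0}(X),g^1_{\s^1}(X))$ maps $\Omega$ into $\D_8(X)^2$. It has a fixed point by Brouwer's theorem. Its fixed points form a compact analytic set, so they are isolated. Condition (G2) holds because $\Lambda_j$ lies to the right of $p_j$.

For good $c$, the map $z\mapsto\log|c_j-z|+i(\arg_z(c_j)+\pi)$ is a branch of $F^{-1}$ on $\C_j\setminus\Lambda_j$. Looking at large negative $z$, we see that its image is the strip $\Sigma_{j-1}$ between the preimages of $\Lambda_j$ with addresses $0\s^j$ and $1\s^j$. Thus (G2) says that $p_{j-1}\in\Sigma_{j-1}$.

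\begin{lem}[Invisibility]\label{lem:invisible}
If $c\in\Omega$ is good, or a limit of good parameters, then no periodic ray of $f_c$ lands at $p_0$.
\end{lem}

\begin{proof}
Let $c$ be good, and suppose that a ray whose address $\rr$ has period $2P$ lands at $p_0$. Its images miss $\Lambda_0$ and $\Lambda_1$, because the addresses differ. So its $n$-th image under $F$ lies in $\Sigma_n$, and $A_n(0)<\sigma^n\rr<A_n(1)$. Put
\[y_n=\sup\{x:A_n(x)<\sigma^n\rr\}\in[0,1].\]
By the definition of $A_n$, the inequality $A_n(x)<\sigma^n\rr$ holds if $x+\alpha_{n+1}<r_n+y_{n+1}$ and fails if $x+\alpha_{n+1}>r_n+y_{n+1}$. Hence $y_n+\alpha_{n+1}=r_n+y_{n+1}$. Summing over a period gives $P\theta\in\Z$, a contradiction.

For limits, it suffices to note that landing at $p_0$ is an open condition on $c$. A landing ray has a fundamental arc inside a disk on which the local inverse of $f_c^P$ at $p_0$ is a contraction, and this inverse maps one end of the arc to the other. The ray down to that arc persists under perturbation, and the contraction then continues it to $p_0$.
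\end{proof}

\subsection*{Making a singular orbit return}

\begin{prop}\label{prop:return}
Let $c^*$ be good, $j\in\{0,1\}$ and $n\ge0$. Then arbitrarily close to $c^*$ there is a good parameter $c$ with $\re F_c^k(c_j)<0$ for some $k\ge n$.
\end{prop}

\begin{proof}
By symmetry let $j=1$. Let $\alpha^*,t_0,t_1$ be the data of $c^*$.

\smallskip\noindent\emph{Step 1: new addresses.}
Choose $\alpha$ converging to $\alpha^*$ from above in both coordinates, and integers $m\to\infty$, such that $\theta$ is irrational and $\alpha_1+m\theta\in\Z$. To do so, pick an irrational $\theta$ slightly larger than $\theta^*$, and use the density of $\{-m\theta\}$ in the interval $(\alpha_1^*,\alpha_1^*+\theta-\theta^*)$. All limits below refer to this sequence, and $m$ is always large.

Let $\s^j$ now denote the addresses for $\alpha$, and put $g^j=g^j_{\s^j}$ and $N=2m+1$. Write $\s^1=u_0u_1\dots$, and let $x_0=\alpha_1$ and $x_{k+1}=\{x_k+\alpha_k\}$, so that $\sigma^k\s^1=A_{k+1}(x_k)$. Then $x_{N-1}=0$, and $x_k>0$ for $k<N-1$ because $\theta$ is irrational. In particular
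\[u_{N-2}=1,\qquad\sigma^{N-1}\s^1=0\s^0.\]

Take small concentric closed balls $\mathcal N\subset\mathcal N'\subset\Omega$ about $c^*$, the second of twice the radius, in which $c^*$ is the only solution of its system (G1). The new addresses converge to the old ones. So $g^j$ is defined on $[t_j,\infty)$ for $c\in\mathcal N'$, and converges uniformly there to the ray with the old address.

\smallskip\noindent\emph{Step 2: the new parameter.}
For $t>t_0$ and $c\in\mathcal N'$ let
\[\ell_c(t)=\log\big(g^0(t)-g^0(t_0)\big),\]
with the continuous branch whose imaginary part tends to $0$ as $t\to\infty$. It is holomorphic in $c$. There is $\varepsilon>0$, independent of $m$, such that $\re\ell_c<0$ on $(t_0,t_0+\varepsilon]$. On this interval put
\[h_c(t)=\Log(c_1-\ell_c(t))+\pi i\in\C_0,\]
so that $F(h_c)=\ell_c$. Since $\pi/2<\im h_c<3\pi/2$, the Schwarz--Pick lemma bounds $|h_c(t)-h_{c^*}(t)|$ by an absolute constant for $c\in\mathcal N$.

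Now $\re h_{c^*}(t)\to\infty$ as $t\to t_0$, while $\re h_{c^*}(t_0+\varepsilon)$ is bounded independently of $m$. So there is a smallest $t'\in(t_0,t_0+\varepsilon)$ with $\re h_{c^*}(t')=T^{N-2}(t_1)$. For $t\in(t_0,t']$ write $\re h_{c^*}(t)=T^{N-2}(\tau(t))$. Then $\tau(t)\ge\tau(t')=t_1$, and $\tau(t)\to\infty$ as $t\to t_0$.

For $c\in\mathcal N$, the point $h_c(t)$ is within a bounded distance of $F^{N-2}(g^1(\tau(t)))$. Pull it back along the orbit of $g^1(\tau(t))$, and call the result $H_c(t)\in\C_1$. All but a fixed number of these pullbacks take place far to the right, where they are the maps $\Log(\,\cdot-c_k)+2\pi iu_k$ and contract by a factor at least $2$. The remaining ones are defined and uniformly Lipschitz on disks of a fixed radius along the ray. Hence $H_c(t)$ is well defined, continuous in $t$ and holomorphic in $c$, and
\begin{equation}\label{eq:close}
H_c(t)-g^1(\tau(t))\to0\quad\text{uniformly for }t\in(t_0,t'],\ c\in\mathcal N.
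\end{equation}
For $t$ close to $t_0$, all the pullbacks are of the first kind.

By \eqref{eq:close}, the system
\begin{equation}\label{eq:system}
c_0=g^0(t_0),\qquad c_1=H_c(t')
\end{equation}
converges uniformly on $\mathcal N$ to the system (G1) of $c^*$. Isolated zeros of holomorphic maps $\C^2\to\C^2$ persist, so \eqref{eq:system} has solutions $c\to c^*$. They are isolated, since they form a compact analytic subset of the interior of $\mathcal N$.

Fix such a $c$ and drop it from the notation. Then $F^{N-1}(c_1)=\ell(t')$ has negative real part. It remains to prove that $c$ is good. The curve $\Lambda_0=g^0([t_0,\infty))$ starts at $c_0$ and satisfies (G2) by continuity. We must show that $c_1$ lies on $g^1$.

\smallskip\noindent\emph{Step 3: a region avoided by the singular orbits.}
The curve $B_1(t)=\ell(t)$, $t>t_0$, is the preimage of $\Lambda_0\setminus\{c_0\}$ with address $0\s^0=A_1(0)$. It crosses $\C_1$ from left to right. Let $V_1$ be the closed region on and below it. Then $p_1\notin V_1$, by (G2) for $\Lambda_0$. We claim that $V_1$ contains no point $F^k(c_j)\in\C_1$ with $k\le N-2$.

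For odd $k$, the point $F^k(c_0)$ is joined to $+\infty$ by $F^k(\Lambda_0)$. This has address $A_1(x)\ge A_1(0)$ for some $x\in[0,1)$, and the inequality is strict because $\s^0$ is not periodic. So it is disjoint from $B_1$ and lies above it.

For even $k\le N-3$, the point $F^k(c_1)$ is joined to $+\infty$ by the curve $F^k\circ H$. The map $F^{N-k}$ sends this curve into $\Lambda_0$ and sends $B_1$ into $F^{N-k-1}(\Lambda_0)$, so the two curves are disjoint. The curve and its successive images tend to $+\infty$ at the heights $2\pi u_k,\dots,2\pi u_{N-3}$, and then within the strip $\pi/2<\im z<3\pi/2$. For $x>0$ slightly smaller than $x_k$, the address $A_1(x)$ begins with $u_k\dots u_{N-3}0$. Since $A_1(0)\le A_1(x)$, the curve lies above $B_1$. This proves the claim.

\smallskip\noindent\emph{Step 4: $c_1$ lies on the ray.}
We define closed regions $V_k\subset\C_k$ for $k\le N$, bounded by curves $B_k(t)$, $t>t_0$, and mapped homeomorphically onto $V_1$ by $F^{k-1}$. If $k<N$, then $c_k\notin V_k$ by Step 3. So we can let $V_{k+1}$ and $B_{k+1}$ be the images of $V_k$ and $B_k$ under the branch of $\log(\,\cdot-c_k)$ for which $\im B_{k+1}(t)\to2\pi u_{N-1-k}$ as $t\to\infty$. By construction,
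\[B_N(t)=g^1(T^{-N}(t))\qquad(t>t_0).\]

We follow the other end of these curves. Let $z\notin V_k$, and consider $\arg_z$ along $B_k$, normalized at $t=\infty$. We show by induction that, as $t\to t_0$,
\begin{equation}\label{eq:arg}
\arg_zB_1(t)\in(-3\pi/2,-\pi/2)\ \text{ eventually},\qquad\arg_zB_k(t)\to0\ \text{ for }k\ge2.
\end{equation}
By continuity in $z$, it suffices to check this for one $z$. For $k=1$ take $z$ high on the imaginary axis, so that $B_1$ misses the vertical half-line above $z$. For $k\ge2$, the previous case shows that $B_k(t)$ tends to $+\infty$ in a horizontal strip as $t\to t_0$. Real parts are bounded below on $V_k$, and we take $z$ to the left of $V_k$.

Apply \eqref{eq:arg} with $z=c_k$. Since $u_{N-2}=1$, for $t$ near $t_0$ we obtain
\[B_2(t)=h(t),\qquad B_{k+1}(t)=\Log(B_k(t)-c_k)+2\pi iu_{N-1-k}\quad(k\ge2).\]
Thus $B_N=H$ near $t_0$, and by uniqueness of lifts on all of $(t_0,t']$. In particular
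\[c_1=g^1(T^{-N}(t')).\]

For parameters near $c$ which satisfy $c_0=g^0(t_0)$, the points $H(t')$ and $g^1(T^{-N}(t'))$ are nearby preimages of $g^0(t')$ under $F^N$. They are therefore equal. Since $c$ is an isolated solution of \eqref{eq:system}, condition (G1) holds with the data $\alpha$, $t_0$ and $T^{-N}(t')$.

Finally, $p_1\notin V_N$ because $F^{N-1}(p_1)=p_1\notin V_1$. By \eqref{eq:arg}, the value $\arg_{p_1}(c_1)$ along $B_N$ is the same whichever end is used to normalize it. So we may compute it along $H((t_0,t'])$. By \eqref{eq:close} it then converges to the corresponding value for $c^*$, and (G2) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $Z$ be the closure in $\Omega$ of the set of good parameters. It is nonempty and locally compact. By Proposition~\ref{prop:return}, each of the relatively open sets
\[\{c\in Z:\ \re F_c^k(c_j)<0\text{ for some }k\ge n\},\qquad j=0,1,\quad n\geq0,\]
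is dense in $Z$. By Baire's theorem some $c$ lies in all of them. After a point with negative real part, the next two iterates of $F$ lie in a fixed bounded set, and one of them is in $\C_0$. So neither singular value of $f_c$ escapes. The repelling fixed point $p_0$ is rationally invisible by Lemma~\ref{lem:invisible}.
\end{proof}

\section{The bound on the number of rationally invisible orbits}\label{sect:FS}

\begin{proof}[Proof of the Main Theorem]
Since no singular value escapes along periodic rays, all periodic rays are unbroken. They land by Theorem~\ref{thm:landing} with $K=\emptyset$. Theorem~\ref{thm:BF} therefore applies and gives (a). The same proof works if all but finitely many singular values lie in a compact forward invariant set $K$, since such a set contains no escaping point.

A transcendental entire function with one singular value is a universal covering of the complement of that value, so it is affinely conjugate to some $e^z+\kappa$. Thus (b) is Theorem~\ref{thm:exp}. The map in Theorem~\ref{thm:example} is a composition of two exponential maps, so it belongs to $\Brays$, and this gives (c).
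\end{proof}

In the same way, the landing assumption can be removed from the Separation Theorem \cite{BF15} for all maps covered by the Main Theorem.

\begin{rem}\label{rem:exp}
The remaining assumption in (a) is needed. The singular value of $e^z$ lies on the real axis, which is the broken ray with address $000\dots$. A periodic ray has a different address, so it and its images avoid $\R$, and hence avoid $\R\pm\pi i$. If it landed at one of the two repelling fixed points in $0<|\im z|<\pi$, all its images would stay in that strip, and its address would be $000\dots$. So $\Ninv\ge2$ for this map, although $q=1$.
\end{rem}

\end{document}
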